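\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{mthm}{Theorem}[section]
\newtheorem{mcor}[mthm]{Corollary}
\newtheorem{mlem}[mthm]{Lemma}
\newtheorem{mprop}[mthm]{Proposition}
\theoremstyle{definition}
\newtheorem{mdef}[mthm]{Definition}
\newtheorem{mcon}[mthm]{Construction}

\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Nilp}{\mathrm{Nilp}}
\newcommand{\At}{\mathrm{At}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\ssp}{\mathrm{SS}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\mon}{\mathrm{mon}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sR}{\mathsf{R}}
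\newcommand{\fg}{\mathfrak{g}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\DeclareMathOperator*{\colim}{colim}

\title{Tameness and Local Constancy of Ramified Automorphic Sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that Betti sheaves with nilpotent singular support on the moduli of $G$-bundles with arbitrary level structure are tame: the automorphic category at every level is induced from Iwahori level. This follows from a local theorem, which identifies the nilpotent Betti categorical representations of the loop group with modules over the universal affine Hecke category. We also prove that, for every reductive group and every level, the automorphic category is locally constant over the moduli of pointed curves.
\end{abstract}
\maketitle

\section{Introduction}
Let $G$ be a connected complex reductive group. Let $X\to S$ be a smooth projective family of connected curves over a smooth complex variety, with a non-empty finite set $\Sigma$ of disjoint sections and a formal coordinate $z$ along each of them. Put $X^\circ=X\setminus\Sigma$ and $LG=\prod_\Sigma G(\!(z)\!)$. Let $I\subset LG$ be the standard Iwahori subgroup, $I^+$ its pro-unipotent radical and $H=I/I^+$. A \textit{level} is a closed subgroup $K\subseteq\prod_\Sigma G[[z]]$ containing a principal congruence subgroup. We write $\Bun^K\to S$ for the stack of $G$-bundles with $K$-level structure.

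The universal nilpotent cone of Nadler and Yun \cite{NY21,NY26} has an analogue $\Nilp_u\subset T^*\Bun^K$ at every level, see Section 4. For an analytic open subset $O\subseteq S$ and a point $s\in S$, the Betti automorphic categories are
\[\cA^K(O)=\Sh_{\Nilp_u}(\Bun^K_O),\qquad \cA^K(s)=\Sh_{\Nilp}(\Bun^K_s).\]
For small $K$ the nilpotent cone is in general not Lagrangian, and the objects of these categories need not be weakly constructible. One might expect them to contain a Betti theory of wild ramification. Our first result says that they do not.

Let $\Sh(K\backslash LG/I^+)^{\mon}$ be the category of sheaves which are locally constant along the right $H$-orbits. For $K=I^+$ this is the universal affine Hecke category $\cH^\mon$.

\begin{mthm}\label{tame}
For every level $K\subseteq I^+$, convolution defines an equivalence
\[\Sh(K\backslash LG/I^+)^{\mon}\underset{\cH^\mon}{\otimes}\Sh_{\Nilp}(\Bun^{I^+}_s)\overset{\sim}{\longrightarrow}\Sh_{\Nilp}(\Bun^K_s).\]
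The same holds for the categories $\cA^K(O)$.
\end{mthm}

Thus Betti geometric Langlands with arbitrary level structure reduces to the tamely ramified conjecture of Ben-Zvi and Nadler \cite{BN}. The statement is special to Betti sheaves. For $D$-modules it fails already when $G=\mathbb{G}_m$, since generalized Jacobians carry irregular connections.

Theorem \ref{tame} has a local source. In Section 3 we define what it means for a smooth Betti categorical representation $\cC$ of $LG$ to be nilpotent. This is a condition on the singular support of its matrix coefficients, and it involves no assumption on depth.

\begin{mthm}\label{local}
The functor $\cC\mapsto\cC^{I^+}$ is an equivalence from nilpotent smooth representations of $LG$ to $\cH^\mon$-module categories.
\end{mthm}

Dhillon and Taylor \cite{DT} identify the monoidal category $\cH^\mon$ with ind-coherent sheaves on the Steinberg stack of the dual group. Theorem \ref{local} turns their tame equivalence into a local Langlands correspondence for all nilpotent representations. In particular, the representations which are expected to match non-trivial Stokes data, see \cite{Dh}, cannot be nilpotent.

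Our third result concerns deformations of the curve.

\begin{mthm}\label{constancy}
For every level $K$, every contractible open subset $O\subseteq S$ and every $s\in O$, restriction is an equivalence $\cA^K(O)\overset{\sim}{\to}\cA^K(s)$.
\end{mthm}

For $K=\prod_\Sigma G[[z]]$ this is the local constancy conjecture of Nadler and Yun, in the form given in \cite[\S1.3]{NY26}. That case was proved by F\ae rgeman and Kj\ae rsgaard \cite{FK}, using Eisenstein series and the non-vanishing of Whittaker coefficients. Kj\ae rsgaard \cite{Kj} found a simpler route in semi-simple rank $1$, by proving that $\Nilp_u\widehat{+}\Nilp_u$ is non-characteristic, and showed that this estimate fails for $\mathrm{GL}_3$. We use a different estimate, which holds in every rank. Neither Eisenstein series nor Whittaker coefficients enter the proof.

\subsection{Vector space analogue}
The mechanism behind Theorems \ref{tame} and \ref{local} is visible on a vector space $V$. A Betti sheaf with singular support in $V\times W^\perp$ is constant along the subspace $W$. Now let $W$ move in a compact family, and suppose only that the singular codirections lie in the union of the subspaces $W^\perp$. We show that the sheaf is then obtained, by finitely many cones and retracts, from integrals of sheaves each of which is constant along one member of the family. No condition at infinity is needed.

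We apply this to the Moy--Prasad quotients of the loop group. A nilpotent Higgs field annihilates a Borel subalgebra, so its leading term lies in a union of this kind. Each application lowers the depth.

\subsection{Idea of the proof of local constancy}
Theorem \ref{local} reduces Theorem \ref{constancy} to the level $I^+$. In place of sums of nilpotent Higgs fields on one bundle, we consider two families of Higgs bundles which are isomorphic over the generic point of a discrete valuation ring. The Cartan decomposition shows that such a collision never produces a characteristic covector. It follows that the kernel of the identity functor is non-characteristic over $S$. Hecke functors preserve this property, and we deduce that the kernel of the projector onto nilpotent sheaves has singular support in the universal nilpotent cone. Applying the projector to small balls gives generators with locally constant mapping complexes.

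\subsection{Earlier work}
Depth reduction along unstable leading terms is due to Moy and Prasad \cite{MP}, and was categorified for $D$-modules by Yang \cite{Ya}. Dhillon and F\ae rgeman \cite{DF} introduced singular support for categorical representations and proved the analogue of Theorem \ref{local} for $D$-modules on finite-dimensional reductive groups. Our step in depth zero is the argument of \cite{BGO}. Cutting off singular support by Fourier--Sato kernels goes back to Kashiwara--Schapira and Tamarkin, see \cite{GS,Zha}.

The projector is a version of Beilinson's, and the Hecke modification in Lemma \ref{detect} is the one used in \cite{AGKRRV}. Local acyclicity of the diagonal is also used in \cite{GR}. The use of generators with locally constant mapping complexes, and the passage to perverse cohomology in Proposition \ref{kernel}, follow \cite{FK}. Lemma \ref{collision} is a non-abelian form of the computation in \cite[Lemma 5.5]{Kj}.

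\subsection{Conventions}
Sheaves are unbounded complexes of vector spaces over a field $E$ of characteristic $0$, in the analytic topology. We use the results of \cite{KS} for unbounded complexes, see \cite{RS}. Sheaves on stacks are defined by smooth descent. A \textit{chart} is a smooth map from a variety, or from an analytic open subset of one. Module categories are stable and presentable, and tensor products are taken among such categories. Thus $\Sh(M)\otimes\Sh(M')\simeq\Sh(M\times M')$. The \textit{thick closure} of a set of objects is its closure under shifts, cones and retracts. A \textit{symmetric cone} is a closed subset stable under scaling by $\RR^\times$. Complex covectors are identified with their real parts.

\section{Singular Support for Group Actions}
In this section we prove the statement about vector spaces described above, in a form which applies to module categories.

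\begin{mdef}
Let $M$ be a manifold and $\Lambda\subseteq T^*M$ a symmetric cone. A sheaf $T$ on $M$ is \textit{$\Lambda$-null} if $\Gamma_c(M,T\otimes F)=0$ for all $F\in\Sh_\Lambda(M)$.
\end{mdef}

\begin{mlem}\label{slices}
Let $\Lambda\subseteq T^*M$ be a symmetric cone.
\begin{enumerate}
\item A sheaf $F$ lies in $\Sh_\Lambda(M)$ if and only if $\Gamma_c(M,T\otimes F)=0$ for all $T$ in the left orthogonal of $\Sh_\Lambda(M)$.
\item Let $Z$ be a locally compact Hausdorff space of finite dimension and $F\in\Sh(Z\times M)$. If all slices $F|_{\{p\}\times M}$ lie in $\Sh_\Lambda(M)$, then so does $\pr_{M!}F$.
\item If $Z$ is a manifold and $\ssp(F)\subseteq T^*Z\times\Lambda$, then all slices lie in $\Sh_\Lambda(M)$.
\end{enumerate}
\end{mlem}
\begin{proof}
The subcategory $\Sh_\Lambda(M)$ is closed under limits and colimits, so it is the right orthogonal of its left orthogonal. We have $\Hom(T,\mathbb{D}F)=\Gamma_c(M,T\otimes F)^\vee$, and over a field $\ssp(\mathbb{D}F)=-\ssp(F)$, see \cite[Exercise V.13]{KS}. This proves (1).

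For (2), let $T$ be in the left orthogonal. By (1) and base change, all stalks of $\pr_{Z!}(T\otimes F)$ vanish. Hence $\Gamma_c(M,T\otimes\pr_{M!}F)=0$, and (1) applies again. Part (3) is a case of the inverse image estimate \cite[Corollary 6.4.4]{KS}.
\end{proof}

For a Lie group $Q$, the category $\Sh(Q)$ is monoidal under $F*F'=m_!(F\boxtimes F')$. Let $\cZ\subseteq(\mathrm{Lie}\,Q)^\vee$ be a symmetric cone stable under the coadjoint action.

\begin{mdef}
A $\Sh(Q)$-module $\cC$ has \textit{singular support in $\cZ$} if every $(Q\times\cZ)$-null sheaf acts by zero on $\cC$.
\end{mdef}

For dualizable $\cC$, Lemma \ref{slices}(1) shows that this holds exactly when all matrix coefficients have singular support in $Q\times\cZ$, which is the condition of \cite{DF}.

\begin{mlem}\label{moment}
Let $Q$ act on a smooth stack $Y$, and suppose that the moment map sends $\ssp(F)$ into $\cZ$. Then $T*F=0$ for every $(Q\times\cZ)$-null sheaf $T$.

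Moreover, let $Q'\subseteq Q$ be a closed subgroup, and let $\cZ'$ be an invariant symmetric cone containing the restriction of $\cZ$ to $\mathrm{Lie}\,Q'$. Then a $\Sh(Q)$-module with singular support in $\cZ$ has singular support in $\cZ'$ as a $\Sh(Q')$-module.
\end{mlem}
\begin{proof}
The stalk of $T*F$ at $y$ is $\Gamma_c(Q,T\otimes o_y^*F)$, where $o_y(g)=g^{-1}y$. For a chart $U$ through $y$, the sheaf $o_y^*F$ is a slice of the pullback of $F$ along the smooth map $Q\times U\to Y$. By Lemma \ref{slices}(3) it has singular support in $Q\times\cZ$, so the stalk vanishes.

Applied to the action of $Q'$ on $Q$, this argument shows that restriction sends $\Sh_{Q\times\cZ}(Q)$ into $\Sh_{Q'\times\cZ'}(Q')$. So a null sheaf on $Q'$ remains null on $Q$.
\end{proof}

Let a compact Lie group $L_c$ act linearly on a real vector space $V$, and let $W_1,\dots,W_m$ be subspaces. Let $R_i\in\Sh(V)$ be the $!$-pushforward of the constant sheaf along the action map $L_c\times W_i\to V$.

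\begin{mprop}\label{waves}
Let $\cC$ be a $\Sh(V)$-module with singular support in $\cZ=\bigcup_iL_c\cdot W_i^\perp$. Then $\cC$ is the thick closure of the objects $R_i*F$ with $F\in\cC$.
\end{mprop}
\begin{proof}
Let $\Omega\subset V^\vee\setminus\cZ$ be a non-empty open convex cone with $\overline\Omega\cap\cZ=\{0\}$, and let $\gamma\subset V$ be its polar cone. We first show that $E_\gamma$ is $(V\times\cZ)$-null.

Suppose $\ssp(F)\subseteq V\times\cZ$. Since $\ssp(E_\gamma)\subseteq V\times\overline\Omega$, we have $\ssp(E_\gamma\otimes F)\subseteq V\times(\cZ+\overline\Omega)$ by \cite[Proposition 5.4.14]{KS}. Choose $\xi\in\Omega$. It is proper and non-negative on $\gamma$. Also $-\xi\notin\cZ+\overline\Omega$, because $\xi+\overline\Omega\subseteq\Omega$ and $\cZ=-\cZ$. Hence $F'=\xi_!(E_\gamma\otimes F)$ is supported in $[0,\infty)$ and has no negative covector in its singular support. By the microlocal Morse lemma, $\Gamma([-1,b],F')\to F'_b$ is an isomorphism for all $b>0$. Thus $\Gamma_c((-\infty,b),F')=0$, and taking the colimit over $b$ gives $\Gamma_c(V,E_\gamma\otimes F)=0$.

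The Fourier--Sato transform is an equivalence between conic sheaves on $V$ and on $V^\vee$. It takes convolution to tensor product, $E_\gamma$ to $E_\Omega$, and $E_W$ to a shift of $E_{W^\perp}$ for a subspace $W$, see \cite[\S3.7]{KS}. Let $e$ be the sheaf with transform $E_\cZ$. The cones $\Omega$ cover $V^\vee\setminus\cZ$ and are stable under non-empty finite intersections. So the fiber of $\delta_0\to e$ is a colimit of sheaves $E_\gamma$, and $e$ acts as the identity on $\cC$.

By base change, the stalk at $\psi$ of the transform of $R_i$ is a shift of the cohomology of the compact set $\{l\in L_c:\psi\in l\cdot W_i^\perp\}$. Hence the transform $\widehat R$ of $R=\bigoplus R_i$ is semi-algebraically constructible, with non-zero stalk at each point of $\cZ$. Decompose $\cZ$ into the origin and finitely many cones over open simplices, on each of which $\widehat R$ is constant. For each piece $\sigma$, a shift of $E_\sigma$ is a summand of $\widehat R\otimes E_\sigma$. Therefore $e$ lies in the thick closure of the sheaves $R*A$, $A\in\Sh(V)$, and the proposition follows.
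\end{proof}

For a unipotent subgroup $W$ of a complex algebraic group $Q$, the dualizing sheaf $\omega_W$ is an idempotent algebra in $\Sh(Q)$. Its image on a module $\cC$ is the full subcategory $\cC^W$ of invariants, and $\omega_W*(-)$ is left adjoint to the inclusion.

\begin{mlem}\label{descent}
Let $L_c\subseteq Q$ be a compact subgroup, let $W_1,\dots,W_m\subseteq Q$ be unipotent subgroups, and let $\Phi:\cC\to\cC'$ be a map of $\Sh(Q)$-modules. Suppose that $\cC$ is the thick closure of the images of the action functors
\[\rho_i:\Sh(L_c)\otimes\cC^{W_i}\to\cC,\]
and likewise for $\cC'$. If $\Phi$ is an equivalence on $W_i$-invariants for all $i$, then $\Phi$ is an equivalence.
\end{mlem}
\begin{proof}
The functor $\rho_i$ is obtained by applying $-\otimes_{\Sh(Q)}\cC$ to the map of right modules $m_*:\Sh(L_c)\otimes\Sh(Q)^{W_i}\to\Sh(Q)$, where $m:L_c\times Q\to Q$ is proper. The left adjoint of $m_*$ is $m^*$ followed by $W_i$-averaging, which is again a map of right modules. So $\rho_i$ has a left adjoint $\rho_i^L$, and the adjunction is compatible with $\Phi$. Therefore
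\[\Hom(F,\rho_iF')=\Hom(\rho_i^LF,F')\simeq\Hom(\rho_i^L\Phi F,\Phi F')=\Hom(\Phi F,\Phi\rho_iF').\]
Passing to the thick closure shows that $\Phi$ is fully faithful. Its image is thick and contains the images of the functors $\rho_i$ for $\cC'$, so it is all of $\cC'$.
\end{proof}

Note that $\rho_i\rho_i^L$ is, up to shift, convolution with the $!$-pushforward of the constant sheaf along $L_c\times W_i\to Q$, $(l,w)\mapsto lwl^{-1}$.

\section{Nilpotent Representations of Loop Groups}
In this section we prove Theorem \ref{local}. Replacing $G$ by $\prod_\Sigma G$, we assume that $LG=G(\!(z)\!)$. We regard $H$ as a maximal torus of $G$. All levels in this section are contained in $I^+$.

\subsection{The setup}
Put $\cH(K',K)=\Sh(K'\backslash LG/K)$, where sheaves on the ind-scheme $LG/K$ are defined as the colimit under pushforward over closed subschemes of finite type. These categories compose by $!$-convolution.

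A \textit{smooth representation} of $LG$ is a module over this system. It consists of categories $\cC^K$ with unital and associative actions $\cH(K',K)\otimes\cC^K\to\cC^{K'}$. If $K\subseteq K'$, then $K'/K$ is an affine space, so $\cC^{K'}$ is functorially a retract of $\cC^K$. If $K$ is normal in $K'$, this retract is the category of $K'/K$-invariants.

Let $\mathbf a$ be the closed fundamental alcove of the adjoint group. For $x\in\mathbf a$ and $r\ge0$, the Moy--Prasad subgroup $G_{x,r}$ has Lie algebra
\[\fg_{x,r}=\prod_{\alpha(x)+n\ge r}\fg_\alpha z^n,\]
where $\alpha$ runs through the roots and $0$. The subgroup $G_{x,r+}$ is defined by the strict inequality. The group $Q_{x,r}=G_{x,0}/G_{x,r+}$ acts on $\cC^{G_{x,r+}}$. Each element of $\fg^\vee(\!(z)\!)dz$ which annihilates $\fg_{x,r+}$ under the residue pairing defines a functional on $\mathrm{Lie}\,Q_{x,r}$. Let $\cZ_{x,r}$ be the closure of the set of functionals defined by nilpotent elements.

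\begin{mdef}
A smooth representation $\cC$ is \textit{nilpotent} if, for all $x$ and $r$, the $\Sh(Q_{x,r})$-module $\cC^{G_{x,r+}}$ has singular support in $\cZ_{x,r}$.
\end{mdef}

A nilpotent element $\phi$ annihilates a Borel subalgebra defined over $\CC(\!(z)\!)$. Every $I$-orbit on $(G/B)(\CC(\!(z)\!))=(G/B)(\CC[[z]])$ contains a constant Borel subalgebra containing $\mathrm{Lie}\,H$. Hence
\begin{equation}\label{iwasawa}
\text{an $I$-conjugate of $\phi$ annihilates }\fg_{\lambda\ge0}(\!(z)\!),\text{ for some Weyl conjugate $\lambda$ of $2\rho^\vee$.}
\end{equation}
Here the subscript denotes the sum of the non-negative weight spaces of $\lambda$.

\subsection{Lowering the depth}

\begin{mprop}\label{conservative}
Let $\Phi:\cC\to\cC'$ be a map of nilpotent smooth representations. If $\Phi^{I^+}$ is an equivalence, then $\Phi^K$ is an equivalence for every $K$.
\end{mprop}
\begin{proof}
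Call $K$ good if $\Phi^K$ is an equivalence. A level containing a good level is good. It suffices to prove, for all $r\ge0$, the statement $(*_r)$ that $G_{x,r+}$ is good for every $x\in\mathbf a$. Given $x$, let $L\subset G_{x,0}$ be the Levi subgroup containing $H$, and let $L_c$ be a maximal compact subgroup of $L$.

\textit{Step 1: $(*_0)$ holds.} We have $Q_{x,0}=L$. The images of $I$ and $I^+$ in $L$ are a Borel subgroup $B_L$ and its unipotent radical $N_L$. Let $\mathcal S$ be the pushforward of the constant sheaf along the Springer map $L\times^{B_L}N_L\to L$. By the decomposition theorem, a shift of $\delta_1$ is a summand of $\mathcal S$.

Filter $\mathcal S$ by the Bruhat cells of $L/B_L$. Each cell $\sigma$ is contractible, so it lifts to $L_c$. With the notation of Lemma \ref{descent} for the subgroup $N_L$, it follows that $\mathcal S*F$ is a finite extension of shifts of the objects $\rho(E_\sigma\otimes\rho^LF)$. So that lemma applies, and $G_{x,0+}$ is good.

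\textit{Step 2: if $r>0$ and $(*_{r'})$ holds for all $r'<r$, then $(*_r)$ holds.} Each $G_{y,r}$ with $y\in\mathbf a$ equals $G_{y,r'+}$ for some $r'<r$, so it is good.

Consider the vector group $V=G_{x,r}/G_{x,r+}\subseteq Q_{x,r}$, on which $G_{x,0}$ acts through $L$. For a Weyl conjugate $\lambda$ of $2\rho^\vee$ put $W_\lambda=V_{\lambda\ge0}$. This subspace is stable under a Borel subgroup of $L$, so
\[\cZ=\bigcup_\lambda L\cdot W_\lambda^\perp=\bigcup_\lambda L_c\cdot W_\lambda^\perp\]
is closed. By \eqref{iwasawa} it contains the restriction of $\cZ_{x,r}$ to $V$.

The Weyl group of $L$ acts transitively on the alcoves adjacent to $x$. So we get the same union if we keep only those $\lambda$ for which $y=x+\varepsilon\lambda$ lies in $\mathbf a$ for small $\varepsilon>0$. For such $\lambda$, the preimage of $W_\lambda$ in $G_{x,r}$ is $G_{y,r}$, which is good. By Lemma \ref{moment} and Proposition \ref{waves}, both $\cC^{G_{x,r+}}$ and $\cC'^{\,G_{x,r+}}$ satisfy the hypothesis of Lemma \ref{descent} for the subgroups $W_\lambda$. Hence $G_{x,r+}$ is good.

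\textit{Step 3: $(*_r)$ implies $(*_{r+\varepsilon})$ for some $\varepsilon>0$.} Given $x$, there is $\varepsilon>0$ such that $G_{x,r+}\subseteq G_{y,(r+\varepsilon)+}$ for all $y$ near $x$. The claim follows from the compactness of $\mathbf a$.

The set of $r$ for which $(*_r)$ holds is an initial segment of $[0,\infty)$. By the three steps it is non-empty, closed and open.
\end{proof}

\subsection{Induction from Iwahori level}
Let $\mathbf u\in\Sh(H)$ be the $!$-pushforward of the dualizing sheaf of the universal cover. It is an idempotent algebra, and convolution with it projects onto monodromic sheaves. A $\Sh(H)$-module has singular support in $\{0\}$ exactly if $\mathbf u$ acts as the identity.

Put $\cH=\cH(I^+,I^+)$. An object of $\cH$ is monodromic on the left if and only if it is monodromic on the right, as one checks on each $I$-double coset. Thus $\cH^\mon=\mathbf u*\cH=\cH*\mathbf u$ is a monoidal localization of $\cH$. Its modules are the $\cH$-modules on which $\mathbf u$ acts as the identity.

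\begin{mlem}\label{induced}
The representation $K\mapsto\cH(K,I^+)^\mon$ is nilpotent.
\end{mlem}
\begin{proof}
Let $K=G_{x,r+}$. It is enough to show that null sheaves annihilate each object $F$ supported on a closed subscheme of finite type. As in Lemma \ref{moment}, this follows if the pullback of $F$ along each orbit map $p\mapsto p^{-1}gI^+$, viewed as a sheaf on $Q_{x,r}$, has singular support in $Q_{x,r}\times\cZ_{x,r}$.

By the Bruhat decomposition we may assume that $gIg^{-1}=G_{y,0}$, for a point $y$ in an open alcove of the standard apartment. The pullback is locally constant along the cosets of the image of $G_{x,0}\cap G_{y,0}$. So its singular codirections are conjugate to functionals vanishing on $\fg_{x,0}\cap\fg_{y,0}$. Such a functional is supported on the spaces $\fg_\alpha z^n$ with $\alpha(x)+n\ge0>\alpha(y)+n$, and these satisfy $\alpha(x-y)>0$. Its extension by zero on all other spaces $\fg_\alpha z^n$ is therefore nilpotent.
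\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
For $x$ in the interior of $\mathbf a$ we have $Q_{x,0}=H$, and $\cZ_{x,0}=\{0\}$ by \eqref{iwasawa}. So $\cC^{I^+}$ is an $\cH^\mon$-module when $\cC$ is nilpotent. Conversely, for an $\cH^\mon$-module $\mathcal M$ put
\[\mathrm{Ind}(\mathcal M)^K=\cH(K,I^+)\otimes_\cH\mathcal M=\cH(K,I^+)^\mon\otimes_{\cH^\mon}\mathcal M.\]
This category is generated under colimits by pure tensors, so $\mathrm{Ind}(\mathcal M)$ is nilpotent by Lemma \ref{induced}. The functor $\mathrm{Ind}$ is left adjoint to $\cC\mapsto\cC^{I^+}$, and the unit is an equivalence. The counit is a map of nilpotent representations which is an equivalence at level $I^+$. It is an equivalence by Proposition \ref{conservative}.
\end{proof}

\section{Absolute Higgs Fields with Poles}
In this section we define the universal nilpotent cone at every level, prove Theorem \ref{tame}, and establish the estimate on collisions.

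\subsection{The universal nilpotent cone}
A $G$-bundle $P$ on a curve has a dual Atiyah sequence
\[0\to\Omega\to\At(P)^\vee\to\fg_P^\vee\to0.\]
Extending the terminology of \cite{Kj}, an \textit{absolute Higgs field} is a section $v$ of $\At(P)^\vee\otimes\Omega$ over $X^\circ$. Its image $\phi$ in $\fg_P^\vee\otimes\Omega$ is the underlying Higgs field.

A first order deformation of the curve and the bundle, together with their formal trivializations along $\Sigma$, has a class in $\varprojlim_nH^1(\At(P)(-n\Sigma))$. By Serre duality, $v$ therefore defines a covector on $\Bun^K$ whenever $\phi$ annihilates $\mathrm{Lie}\,K$. Its image in the cotangent space relative to $S$ is $\phi$. The loop group does not change the bundle over $X^\circ$, and this construction is equivariant for its action.

\begin{mdef}
An absolute Higgs field is \textit{nilpotent} if it annihilates $\At(P_B)$ for some $B$-reduction $P_B$ over the generic point of the curve. The cone $\Nilp_u\subset T^*\Bun^K$ consists of the covectors defined by nilpotent absolute Higgs fields.
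\end{mdef}

\begin{mlem}\label{cone}
The cone $\Nilp_u$ is closed, and maps bijectively to the cone of nilpotent Higgs fields in the relative cotangent stack. In particular it is non-characteristic over $S$.
\end{mlem}
\begin{proof}
The annihilator of $\At(P_B)$ maps isomorphically to the annihilator of $\mathfrak b_{P_B}$. So every nilpotent Higgs field has a nilpotent lift. Any two $B$-reductions are generically refined by a common reduction to a maximal torus. Two nilpotent lifts both annihilate its Atiyah bundle, which surjects onto the tangent bundle of the curve. Since they differ by a quadratic differential, they are equal.

Now consider a bundle over a discrete valuation ring. A $B$-reduction on the generic fiber extends over the generic point of the special fiber, because $G/B$ is proper. Hence, if a nilpotent $\phi$ is integral, its nilpotent lift is integral and has nilpotent special fiber. It follows that $\Nilp_u$ is the closure of the lifts of the generic points of the relative cone.
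\end{proof}

For $K=I^+$, the cone $\Nilp_u$ is the Eisenstein cone of Nadler and Yun. We use the following results from \cite[\S\S1.2, 1.4]{NY26}, the second of which goes back to \cite{NY19}.
\begin{itemize}
\item[(NY1)] At level $I^+$, the cone $\Nilp_u$ is Lagrangian, and so is the nilpotent cone $\Nilp_s$ of each fiber.
\item[(NY2)] The Hecke transforms of an object of $\cA^{I^+}(s)$ are locally constant along $X_s^\circ$.
\end{itemize}

\begin{mprop}\label{global}
For each open subset $O\subseteq S$, the categories $\cA^K(O)$ with $K\subseteq I^+$ form a nilpotent smooth representation of $LG$. So do the categories $\cA^K(s)$, and restriction to $s\in O$ is a map of representations.
\end{mprop}
\begin{proof}
The categories $\Sh(\Bun^K_O)$ form a smooth representation, and we check that the action preserves the subcategories $\cA^K(O)$. Let $F\in\cA^K(O)$, and let $T\in\cH(K',K)$ be supported on a closed subscheme $Z\subset LG/K$ of finite type. Choose a level $K''\subseteq K'$ which acts trivially on $Z$. The pullback of $T*F$ to $\Bun^{K''}_O$ is $\pr_!(T\otimes a^*F)$, where
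\[a:Z\times\Bun^{K''}_O\to\Bun^K_O,\qquad(gK,y)\mapsto g^{-1}y.\]
For fixed $g$ this map is smooth and pulls $\Nilp_u$ back into $\Nilp_u$. So $T*F\in\cA^{K'}(O)$ by Lemma \ref{slices}(2).

The moment map for $Q_{x,r}$ is given by the residue pairing with $\phi$. Hence the representation is nilpotent by Lemma \ref{moment}. The case of a fiber is the case where $S$ is a point. The last statement follows from Lemma \ref{cone} and base change.
\end{proof}

Theorem \ref{tame} follows from Proposition \ref{global}, since the functor in its statement is the counit in the proof of Theorem \ref{local}.

\subsection{Collisions of isomorphic Higgs fields}

\begin{mlem}\label{collision}
Let $R$ be a discrete valuation ring over $S$ with uniformizer $t$. Let $P$ and $P'$ be $G$-bundles on $X_R^\circ$, and let $g$ be an isomorphism between their generic fibers. Let $v$ be an absolute Higgs field on $P$, and put $v'=g\cdot v$. If $v$ and the underlying Higgs field of $v'$ are integral and divisible by $t$, then so is $v'$.
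\end{mlem}
\begin{proof}
Since $X_R^\circ$ is normal, we may work over the strict Henselization of its local ring at the generic point of the special fiber. This is a discrete valuation ring with uniformizer $t$, over which both bundles are trivial. By the Cartan decomposition, the trivializations can be chosen so that $g=t^\mu$ for a cocharacter $\mu$. They split the two Atiyah sequences, and we write $v=(\phi,\sigma)$ accordingly. The differential of $t$ relative to $R$ is zero, so $g^{-1}dg=0$. Hence $v'=(g\cdot\phi,\sigma)$, and both components are divisible by $t$.
\end{proof}

From now on put $Y=\Bun^{I^+}$. Let $\Delta:Y\to Y\times_SY$ be the diagonal, and let $F_0$ be the convolution of $\Delta_!E$ with $\mathbf u$ in the second variable. We view $Y\times_SY$ as the stack $\Bun^{I^+}$ for $G\times G$.

\begin{mdef}
A sheaf on $Y$ or on $Y\times_SY$ is \textit{admissible} if it is locally bounded, weakly $\CC$-constructible, monodromic in each variable and non-characteristic over $S$.
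\end{mdef}

\begin{mprop}\label{diagonal}
The sheaf $F_0$ is admissible.
\end{mprop}
\begin{proof}
Fix a quasi-compact open substack of $\Bun_G$, and let $U$ be its preimage in $\Bun^K$, where $K$ is the principal congruence subgroup of large order $n$. Then $U$ is a separated algebraic space. Indeed, a homomorphism between the vector bundles associated with a faithful representation is determined by its restriction to $n\Sigma$, which gives both the absence of automorphisms and the valuative criterion.

Up to shift, the pullback of $F_0$ to $U\times_SU$ is the $!$-pushforward of a local system along the algebraic map $I/K\times U\to U\times_SU$, $(g,y)\mapsto(y,gy)$. So it is bounded, weakly constructible and monodromic in each variable. By Lemma \ref{slices}(2), its singular support lies in the closure of the union of the conormal bundles to the graphs of the elements $g\in I/K$.

Let $\theta$ be a covector in this closure which is pulled back from $S$. The union is constructible. So $\theta$ is the special fiber of a covector over a discrete valuation ring $R$, whose generic fiber is conormal to the graph of some $g$. Its relative components $\phi$ and $-g\cdot\phi$ are divisible by $t$. As $X^\circ_R$ is affine, $\phi$ lifts to an absolute Higgs field $v$ divisible by $t$. Our covector is then $\pr_1^*v-\pr_2^*(g\cdot v)$. It is divisible by $t$ by Lemma \ref{collision}, so $\theta=0$.
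\end{proof}

\section{The Spectral Projector in Families}
In this section we bound the singular support of the kernel of the projector onto nilpotent sheaves. We work over a small ball $D\subseteq S$, and fix a smooth trivialization $X^\circ_D\cong X_a^\circ\times D$.

\subsection{Hecke functors detect non-nilpotent covectors}
For a cocharacter $\lambda$, taken up to conjugacy, let
\[\sH_\lambda:\Sh(\Bun^K_D)\to\Sh(\Bun^K_D\times_DX^\circ_D)\]
be the Hecke functor with kernel $\mathrm{IC}_\lambda$. A sheaf is \textit{Hecke-lisse} if all its Hecke transforms are locally constant along the fibers of $X^\circ_D\to D$. We say that a morphism \textit{vanishes microlocally} at a covector $\xi$ if, on some chart, it becomes zero modulo the sheaves whose singular support does not contain $\xi$.

\begin{mlem}\label{detect}
Let $\xi\in T^*\Bun^K_D$ be a covector whose Higgs field $\phi$ is not nilpotent. There is a cocharacter $\lambda$ with the following property. If $b:F\to F'$ is a morphism such that $\sH_\lambda(b)$ factors through a sheaf which is locally constant along $X^\circ$, then $b$ vanishes microlocally at $\xi$.
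\end{mlem}
\begin{proof}
Identify $\fg^\vee$ with $\fg$. Let $P$ be the bundle underlying $\xi$. Choose a point $y\in X^\circ$ at which $\phi$ is not nilpotent, and a coordinate $w$ at $y$. Let $\mathfrak m$ be the centralizer of the semi-simple part of $\phi(y)$. The map $G\times\mathfrak m\to\fg$ is a submersion at $(1,\phi(y))$, so we can trivialize $P$ near $y$ in such a way that $\phi$ takes values in $\mathfrak m$. Choose a cocharacter $\lambda$ central in $\mathfrak m$ with $\langle\phi(y),\lambda\rangle\neq0$. Let $P'$ be the modification of $P$ by $w^\lambda$. Then $\phi$ is regular on $P'$ at $y$.

Let $p$ and $q$ be the projections from the closed Hecke correspondence of type $\lambda$ to $\Bun^K_D\times_DX^\circ_D$, recording $(P',y)$ and $(P,y)$. Both are proper, and both are smooth near our modification. We may shrink $K$, since Hecke functors commute with the corresponding pullback. For $K$ small, $(P,y)$ and $(P',y)$ have \'etale charts $M_1$ and $M_2$, and $(p,q)$ is an immersion at our modification. After shrinking $M_1$ and $M_2$, a neighborhood $Z$ of the modification is a closed submanifold of $M_2\times M_1$. We pull back $F$, $F'$ and $\xi$ to $M_1$.

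The conormal bundle of $Z$ is a Lagrangian correspondence. Its fiber over $\xi$ is the scheme of those modifications of $P$ in $Z$ on which $\phi$ stays regular. The tangent space to this fiber at $P'$ is the kernel of $\mathrm{ad}\,\phi$ on
\[\fg[[w]]\big/\big(\fg[[w]]\cap\mathrm{Ad}(w^\lambda)\fg[[w]]\big).\]
It vanishes, since $\mathrm{ad}\,\phi(y)$ is invertible on $\fg/\mathfrak m$. So the correspondence is locally the graph of a contact transformation, sending $\xi$ to some $\xi'\in T^*M_2$. Moving the point of modification while keeping $P$ fixed shows that the component of $\xi'$ along $X^\circ$ is $\pm\langle\phi(y),\lambda\rangle\ne0$.

Since $p$ and $q$ are submersions on $Z$, a conormal vector is determined by its base point and either one of its components. After shrinking again, the part of the correspondence lying over a small conic neighborhood of $\xi$ or of $\xi'$ is therefore contained in this graph. By the theorem on quantized contact transformations \cite[Theorem 7.2.1]{KS}, the functor $\Psi$ with kernel $E_Z$ induces an equivalence between the microlocalizations at $\xi$ and $\xi'$.

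Let $B\subset M_1$ be a relatively compact open ball around $(P,y)$. In the Hecke correspondence over $M_2$, the set $Z\cap q^{-1}(B)$ is open and $Z\cap q^{-1}(\overline B)$ is closed. Up to a shift, this gives natural maps
\[\Psi(F\otimes E_B)\to\sH_\lambda F\to\Psi(F\otimes E_{\overline B}).\]
The cone of the composite is $\Psi(F\otimes E_{\partial B})$, which vanishes microlocally at $\xi'$. Thus, microlocally at $\xi'$, the morphism $\Psi(b)$ is a retract of $\sH_\lambda(b)$. The latter vanishes there, because $\xi'$ has a non-zero component along $X^\circ$.
\end{proof}

Taking $b$ to be an identity gives the following.

\begin{mcor}\label{lisse}
At every level, a Hecke-lisse sheaf on $\Bun^K_s$ has nilpotent singular support. In particular, Theorem \ref{tame} applies to all Betti Hecke eigensheaves.
\end{mcor}

Local constancy along $X^\circ$ can be checked on slices. So by (NY2), a sheaf on $Y_D$ is Hecke-lisse exactly if its restriction to each fiber $Y_s$ is nilpotent. The same holds with additional parameters.

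\subsection{The projector}
By rigidity of the Satake category, $\sH_\lambda$ has a left adjoint $\sH_\lambda^L$. It is given, up to shift, by the dual Hecke functor followed by $!$-pushforward along $X^\circ$. The inclusion of the sheaves which are locally constant along $X^\circ$ also has a left adjoint $\ell$. Its kernel is a shift of the local system on $X_a^\circ\times X_a^\circ$ spanned by homotopy classes of paths.

\begin{mcon}\label{projector}
For $F\in\Sh(Y_D)$, let $\sR_\lambda F$ be the pushout of
\[F\longleftarrow\sH_\lambda^L\sH_\lambda F\longrightarrow\sH_\lambda^L\ell\,\sH_\lambda F.\]
The map $F\to\sR_\lambda F$ induces an isomorphism on morphisms to any Hecke-lisse sheaf. By adjunction, $\sH_\lambda F\to\sH_\lambda\sR_\lambda F$ factors through $\ell\,\sH_\lambda F$. Choose a sequence $\lambda_1,\lambda_2,\dots$ in which each cocharacter occurs infinitely often, and put
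\[\Pi F=\colim_n\sR_{\lambda_n}\cdots\sR_{\lambda_1}F.\]
Then $\Pi$ is left adjoint to the inclusion of the Hecke-lisse sheaves.
\end{mcon}

The construction works with parameters, and commutes with $*$-pullback, tensor product and $!$-pushforward in them. Let $\cP\in\Sh(Y_D\times_DY_D)$ be the result of applying $\Pi$ to $\Delta_!E$ in the second variable. For a chart $f:U\to Y_D$ and $T\in\Sh(U)$ we then have
\begin{equation}\label{formula}
\Pi(f_!T)\simeq\pr_{2!}(\pr_1^*T\otimes\cP|_{U\times_DY_D}).
\end{equation}

\begin{mlem}\label{preserve}
The functors $\sR_\lambda$ preserve admissible sheaves.
\end{mlem}
\begin{proof}
The surface $X_a^\circ$ is homotopy equivalent to a finite graph. So the kernel of $\ell$ is, up to shift, the cone of a map between finite sums of external products of local systems. It is thus enough to treat the functors $F\mapsto\pr_!(\sH_\mu F\otimes\mathcal L)$, where $\mathcal L$ is a local system on $X_a^\circ$.

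Let $\mathrm{Hk}$ classify two points $P'$ and $P$ of $Y$, a point $y$ of the complete curve, and an isomorphism away from $y$ between the underlying bundles with Iwahori structure. Let $p$ and $q$ record $P'$ and $P$. Over $X^\circ$, this is the product of the usual Hecke correspondence with $H$. Since $F$ is monodromic, our functor sends it to $p_!(q^*F\otimes\mathcal K)$, where $\mathcal K$ is the extension by zero of $(\mathrm{IC}_\mu\otimes\mathcal L)\boxtimes\mathbf u$.

Choose a local relative coordinate on $X$, centered at $\Sigma$ if we are near $\Sigma$, and a local trivialization of $P$. On the support of $\mathcal K$, they identify $q$ locally with a projection $U\times Z\to U$. Here $U$ is a chart of $Y$ and $Z$ is an analytic space independent of the point of $D$. They also identify $q^*F\otimes\mathcal K$ with an external product. So this sheaf is weakly constructible and non-characteristic over $D$, a condition which on a singular space is tested in any local embedding over $D$.

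On the support of $\mathcal K$, the map $p$ is an $H$-torsor followed by a projective morphism, see \cite{Ga,Zhu}. Our sheaf is locally constant along the torsor. Hence both pushforwards preserve the two properties, the second by \cite[Propositions 5.4.4 and 8.5.7]{KS}. Local boundedness and monodromicity are clear.
\end{proof}

\begin{mprop}\label{kernel}
The singular support of $\cP$ is contained in
\[\Lambda=\{\pr_1^*v_1+\pr_2^*v_2: v_1,v_2\in\Nilp_u\}.\]
\end{mprop}
\begin{proof}
We first show that $\cP$ is also Hecke-lisse in the first variable. Let $f:U\to Y_s$ be a chart, and let $T$ be left orthogonal to $\Sh_\Nilp(U)$. By Corollary \ref{lisse} we have $\Pi(f_!T)=0$. By \eqref{formula} and Lemma \ref{slices}(1), each slice $\cP|_{U\times\{y\}}$ is nilpotent, and the claim follows from (NY2).

A Hecke-lisse sheaf is monodromic, since it is nilpotent on fibers. So $\cP$ is the universal sheaf under $F_0$ which is Hecke-lisse in both variables. Running Construction \ref{projector} alternately in the two variables gives $\cP=\colim F_n$. Each $F_n$ is admissible, by Proposition \ref{diagonal} and by Lemma \ref{preserve} for $G\times G$.

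The cone $\Lambda$ is the universal nilpotent cone for $G\times G$, so it is Lagrangian. Suppose that a component of $\ssp(F_n)$ has nilpotent Higgs fields. Since it is non-characteristic, its image in the relative cotangent bundle has the same dimension as the image of $\Lambda$. So it has locally the same image as a component of $\Lambda$. Both are then conormal to the same subvariety, and our component is contained in $\Lambda$.

Work on a relatively compact chart, where $\ssp(F_n)$ has finitely many components. Consider one which is not contained in $\Lambda$. Choose on it a covector $\xi$ with non-nilpotent Higgs field, which is a smooth point of $\ssp(F_n)\cup\ssp(F_m)$ for every $m$. By Lemma \ref{detect}, the map $F_n\to F_m$ is zero on microlocal stalks at $\xi$ for $m$ large. Microlocal stalks are exact for the perverse t-structure on weakly constructible sheaves \cite[Theorem 10.3.12]{KS}. Hence, for $m$ large, the image of ${}^pH^iF_n\to{}^pH^iF_m$ has singular support in $\Lambda$.

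It follows that $\colim_n{}^pH^iF_n$ lies in $\Sh_\Lambda$, and so does $\colim_n{}^p\tau_{[i,j]}F_n$ for all $i\le j$. The perverse t-structure is at bounded distance from the standard one, so $\cP$ is obtained from these sheaves by a limit over $i$ and a colimit over $j$. Both operations preserve $\Sh_\Lambda$.
\end{proof}

\section{Local Constancy at Every Level}
In this section we prove Theorem \ref{constancy}. We write $\cA=\cA^{I^+}$.

\subsection{Test balls}
Let $a\in S$, and let $f:U_0\times D\to Y_D$ be a chart, where $U_0\subseteq\CC^n$ is open and $D$ is a small ball around $a$. A \textit{test ball at $a$} is a closed ball $C\subset U_0$ in a complex affine subspace, such that $\ssp(E_C)$ meets $\Nilp_a$ only in the zero section. After shrinking $D$, the same holds for $\Nilp_s$ for all $s\in D$. Put $T_C=\mathcal{H}om(E_{C\times D},E)$ and $A_C=\Pi(f_!T_C)$.

\begin{mlem}\label{test}
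We have $A_C\in\cA(D)$. For $O\subseteq D$ open and $F\in\cA(O)$, the sheaf $O'\mapsto\Hom(A_C|_{O'},F|_{O'})$ on $O$ is locally constant. Its stalk at $s$ is $\Hom(A_{C,s},F_s)$. Up to shift, $A_{C,s}$ corepresents $\Gamma(C,f^*(-))$ on $\cA(s)$, so it is compact.
\end{mlem}
\begin{proof}
The sum of a covector in $\ssp(T_C)$ and a covector in $\Nilp_u$ has zero component along $U_0$ only if both are zero. By Proposition \ref{kernel}, the tensor product in \eqref{formula} is therefore non-characteristic, and its proper pushforward has singular support in $\Nilp_u$, see \cite[Propositions 5.4.14 and 5.4.4]{KS}.

The sheaf $F$ is Hecke-lisse, so $\Hom(A_C,F)=\Hom(T_C,f^!F)$. By the same non-characteristic condition, $\mathcal{H}om(T_C,f^!F)\simeq E_{C\times O}\otimes f^!F$, and the proper pushforward of this sheaf to $O$ has singular support in the zero section. The same computation applies on a fiber, and proper base change identifies the stalks.
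\end{proof}

\begin{mlem}\label{generate}
Let $s_k\to a$ in $S$, and let $F_k\in\cA(s_k)$ be sheaves whose supports all meet a fixed quasi-compact open substack of $Y$. Then there is a test ball $C$ at $a$ such that $\Gamma(C,f^*F_k)\neq0$ for infinitely many $k$.
\end{mlem}
\begin{proof}
Every $G$-bundle on a curve over an algebraically closed field is generically trivial. So a quasi-compact part of $\Bun^I$ lies in the image of a space of bounded iterated Hecke modifications of the trivial bundle, equipped with flags along $\Sigma$. This space is projective over $S$. The supports of the $F_k$ are $H$-stable, so they accumulate at a point over $a$ in some affine chart $U$.

By (NY1) the sheaf $F_k$ is weakly constructible, and each irreducible component of its support is the image of a component of $\Nilp_{s_k}$. These subvarieties have bounded degree in a projective closure of $U$, and their number is bounded. By compactness of Chow varieties, we may pass to a subsequence such that, for each $e$, the union of the $e$-dimensional components converges in $U$ to a subvariety $Z_e\subseteq U_a$. It is empty or of pure dimension $e$. Let $d$ be maximal with $Z_d\ne\emptyset$.

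Near a general point of $Z_d$, choose relative coordinates with values in a product of balls $B^{n-d}\times B^d$, such that $Z_d=\{0\}\times B^d$ and no other $Z_e$ meets this neighborhood. After shrinking, the support of $F_k$ is finite and surjective over $B^d$ for $k$ large.

By Sard's theorem, for almost every $w\in B^d$ the slice $B^{n-d}\times\{w\}$ is transverse to a stratification whose conormal bundles contain $\Nilp_a$. For almost every $w$ it also contains, for each large $k$, a point where $F_k$ has non-zero stalk. A ball $C$ of general radius around $(0,w)$ in such a slice is a test ball. For $k$ large, the restriction of $F_k$ to $C$ is non-zero and has finite support.
\end{proof}

Taking a constant sequence shows that the objects $A_{C,a}$ are compact generators of $\cA(a)$.

\subsection{Transport along general paths}
The neighborhood on which $A_C$ is defined depends on $C$. To extend these objects we use the following consequence of generic topological triviality.

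\begin{mlem}\label{generic}
Fix a countable cover of $Y$ by affine charts. There is a countable union $S'$ of nowhere dense closed subvarieties of $S$ with the following property. For each smoothly embedded interval $J\subset S\setminus S'$ there are compatible equivalences $\cA(s)\simeq\cA(s')$ for $s,s'\in J$. They preserve vanishing on each chart of the cover. They take $F_s$ to $F_{s'}$ whenever $F\in\cA(O)$ and $O$ contains the part of $J$ between $s$ and $s'$.
\end{mlem}
\begin{proof}
The nerve of the cover consists of countably many varieties $U$. By descent it suffices to show that, for each $U$ and for $J$ in a dense Zariski open subset of $S$, restriction is an equivalence from the sheaves on $U_J$ with singular support in the pullback of $\Nilp_u$ to $\Sh_\Nilp(U_s)$.

Choose a Whitney stratification of a compactification of $U$ over $S$, such that $U$ is a union of strata and $\Nilp_u$ lies in the union of their conormal bundles. Over a dense open subset of $S$ the strata are submersive and the stratified family is topologically locally trivial \cite{Ve}. So restriction from $U_J$ to $U_s$ is an equivalence on sheaves which are locally constant along the strata.

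The condition on singular support says that the microlocal stalks vanish at the generic conormal vectors outside $\Nilp_u$. After shrinking the open subset, these vectors are fiberwise dense in the corresponding conormal bundles, and also form a topologically locally trivial family. Microlocal stalks are locally constant on this family. So the condition holds over $J$ if and only if it holds over $s$.
\end{proof}

\subsection{Extending compact objects}
Call $A\in\cA(O)$ \textit{perfect} if, locally on $O$, it lies in the thick closure of the objects $A_C$. Its fibers are compact. By Lemma \ref{test}, if $O$ is contractible and $A$ is perfect, then
\begin{equation}\label{hom}
\Hom(A,F)\overset{\sim}{\longrightarrow}\Hom(A_s,F_s)\qquad\text{for all }F\in\cA(O)\text{ and }s\in O.
\end{equation}
In particular, restriction identifies the perfect objects over $O$ with a thick subcategory of $\cA(s)$.

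\begin{mprop}\label{extend}
Let $D$ be an open ball with center $a$, relatively compact in a coordinate neighborhood of $S$. Every compact object of $\cA(a)$ extends to a perfect object over $D$.
\end{mprop}
\begin{proof}
The object lies in the thick closure of finitely many $A_{C,a}$, so it extends to a small ball. By \eqref{hom} extensions are unique, so they glue over increasing unions of balls. It remains to show that a perfect object $A$ over a concentric ball $D'\subseteq D$ extends to a neighborhood of $\overline{D'}$.

Let $b\in\partial D'$. There is an open segment $J\subset D'\setminus S'$ with endpoint $b$, because a very general complex line through $b$ meets $S'$ in a countable set. Use Lemma \ref{generic} to identify the categories $\cA(s)$, $s\in J$, with a single category $\cA_J$. For each test ball $C$ at $b$, the objects $A_{C,s}$ with $s\in J$ close to $b$ define one compact object of $\cA_J$.

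These objects generate $\cA_J$. Indeed, a non-zero object of $\cA_J$ is non-zero on one fixed chart for all $s\in J$, so Lemma \ref{generate} applies to its values along a sequence tending to $b$. Hence the compact object of $\cA_J$ defined by $A$ lies in the thick closure of finitely many of them.

Let $D_b$ be a ball centered at $b$ over which these finitely many $A_C$ are defined, and choose $s\in J\cap D_b$. By \eqref{hom} over $D_b$, there is a perfect object over $D_b$ with fiber $A_s$. By \eqref{hom} over the convex set $D_b\cap D'$, it agrees with $A$ there. Every non-empty finite intersection of the balls $D_b$ is convex and meets $D'$. So \eqref{hom} shows that these local extensions agree on overlaps, up to a contractible space of choices. They therefore glue.
\end{proof}

\begin{proof}[Proof of Theorem \ref{constancy}]
First let $K=I^+$. Let $O$ be a convex open set in a coordinate neighborhood, so small that each $s\in O$ is the center of a ball as in Proposition \ref{extend} containing $O$. Then every compact object of every $\cA(s)$ with $s\in O$ extends to a perfect object over $O$.

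By \eqref{hom}, the perfect objects are compact in $\cA(O)$. They generate it, since a sheaf in their right orthogonal vanishes on each fiber. Restriction to $s$ preserves colimits and identifies them with the compact objects of $\cA(s)$. So it is an equivalence. Thus $\cA$ is a locally constant sheaf of categories with fibers $\cA(s)$, and the theorem follows at level $I^+$ for every contractible $O$.

By Proposition \ref{global}, the functors $\cA^K(O)\to\cA^K(s)$ for $K\subseteq I^+$ form a map of nilpotent smooth representations. They are all equivalences by Proposition \ref{conservative}.

Finally, an arbitrary level $K$ contains a principal congruence subgroup $K'\subseteq I^+$, which is normal in $K$. Singular support can be checked after pullback to $\Bun^{K'}$. So $\cA^K(O)$ and $\cA^K(s)$ are the categories of $K/K'$-equivariant objects in $\cA^{K'}(O)$ and $\cA^{K'}(s)$, and the result follows from the case of $K'$.
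\end{proof}

\begin{thebibliography}{AGKRRV}
\bibitem[AGKRRV]{AGKRRV} D. Arinkin, D. Gaitsgory, D. Kazhdan, S. Raskin, N. Rozenblyum and Y. Varshavsky, \textit{The stack of local systems with restricted variation and geometric Langlands theory with nilpotent singular support}, arXiv:2010.01906.
\bibitem[BGO]{BGO} D. Ben-Zvi, S. Gunningham and H. Orem, \textit{Highest weights for categorical representations}, Int. Math. Res. Not. (2020).
\bibitem[BN]{BN} D. Ben-Zvi and D. Nadler, \textit{Betti geometric Langlands}, arXiv:1606.08523.
\bibitem[Dh]{Dh} G. Dhillon, \textit{An informal introduction to categorical representation theory and the local geometric Langlands program}, arXiv:2205.14578.
\bibitem[DF]{DF} G. Dhillon and J. F\ae rgeman, \textit{Singular support for $G$-categories}, arXiv:2410.18360.
\bibitem[DT]{DT} G. Dhillon and J. Taylor, \textit{Tame local Betti geometric Langlands}, arXiv:2501.14157.
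\bibitem[FK]{FK} J. F\ae rgeman and M. Kj\ae rsgaard, \textit{Local constancy of the Betti automorphic category over the moduli of curves}, arXiv:2610.12384.
\bibitem[Ga]{Ga} D. Gaitsgory, \textit{Construction of central elements in the affine Hecke algebra via nearby cycles}, Invent. Math. 144 (2001).
\bibitem[GR]{GR} D. Gaitsgory and S. Raskin, \textit{Geometric Langlands in positive characteristic from characteristic zero}, arXiv:2508.02237.
\bibitem[GS]{GS} S. Guillermou and P. Schapira, \textit{Microlocal theory of sheaves and Tamarkin's non displaceability theorem}, in Homological Mirror Symmetry and Tropical Geometry, Springer, 2014.
\bibitem[KS]{KS} M. Kashiwara and P. Schapira, \textit{Sheaves on Manifolds}, Springer, 1990.
\bibitem[Kj]{Kj} M. Kj\ae rsgaard, \textit{Collisions of nilpotent Higgs fields}, arXiv preprint, October 2026.
\bibitem[MP]{MP} A. Moy and G. Prasad, \textit{Unrefined minimal $K$-types for $p$-adic groups}, Invent. Math. 116 (1994).
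\bibitem[NY19]{NY19} D. Nadler and Z. Yun, \textit{Spectral action in Betti geometric Langlands}, Israel J. Math. 232 (2019).
\bibitem[NY21]{NY21} D. Nadler and Z. Yun, \textit{Automorphic gluing functor in Betti geometric Langlands}, arXiv:2105.12318.
\bibitem[NY26]{NY26} D. Nadler and Z. Yun, \textit{The global nilpotent cone for universal curves}, arXiv:2603.01261.
\bibitem[RS]{RS} M. Robalo and P. Schapira, \textit{A lemma for microlocal sheaf theory in the $\infty$-categorical setting}, Publ. Res. Inst. Math. Sci. 54 (2018).
\bibitem[Ve]{Ve} J.-L. Verdier, \textit{Stratifications de Whitney et th\'eor\`eme de Bertini--Sard}, Invent. Math. 36 (1976).
\bibitem[Ya]{Ya} D. Yang, \textit{Categorical Moy--Prasad theory}, arXiv:2104.12917.
\bibitem[Zha]{Zha} B. Zhang, \textit{A remark on continuous K-theory and Fourier--Sato transform}, arXiv:2506.02329.
\bibitem[Zhu]{Zhu} X. Zhu, \textit{On the coherence conjecture of Pappas and Rapoport}, Ann. of Math. 180 (2014).
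\end{thebibliography}
\end{document}
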